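\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=(\alph*),itemsep=0pt}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\MLkSC}{\mathrm{MLkSC}}
\newcommand{\MSSC}{\mathrm{MSSC}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\sclp}{\text{SC-LP}}
\newcommand{\optmlk}{\mathrm{OPT}_{\mathrm{MLk}}}
\newcommand{\optms}{\mathrm{OPT}_{\mathrm{MS}}}
\newcommand{\qp}{n^{O(\log\log n)}}
\newcommand{\mate}{\operatorname{mate}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\eps}{\varepsilon}

\title{\Large\bf Approximating Star Covers under Every Symmetric Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A star cover of a metric space $(F\cup C,d)$ opens some facilities of $F$, each at most once, and assigns every client of $C$ to an open facility. We measure the load of a facility by an arbitrary monotone symmetric norm of the distances to its clients. The $\ell_1$ norm gives the classical star cover problems.

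We give a deterministic algorithm, running in time $\qp$, that opens at most $k$ facilities and whose maximum load is within an absolute constant of the optimum for $k$ facilities. The best published ratio without extra facilities was $O(k)$, even for $\ell_1$. Our guarantee is beyond the configuration LP, whose integrality gap we show to be $\Omega(\log\log n/\log\log\log n)$ even when all facilities coincide and all may be opened.
\end{abstract}

\section{Introduction}

In a star cover problem each facility pays for serving its own clients, and we want no facility to pay too much. The payment is usually the sum of the distances to the clients. It could also be the largest distance, an $\ell_p$ norm of the distances, or the sum of the ten longest ones. In this work we treat all such choices at once.

Let $F$ be a set of facilities, $C$ a set of clients, $d$ a metric on $F\cup C$, and $n=|F|+|C|$. Distinct points may be collocated. Let $\|\cdot\|$ be a norm on $\mathbb R^{C}$ that is \emph{monotone} (nondecreasing in each coordinate on nonnegative vectors) and \emph{symmetric} (invariant under permutations of the coordinates). It is given by a value oracle. A \emph{star} is a pair $(i,J)$ with $i\in F$ and $J\subseteq C$. Its \emph{load} is the norm of the vector with entries $d(i,j)$ for $j\in J$ and zeros elsewhere. A \emph{star cover} is a family of stars with distinct facilities whose client sets partition $C$. Its \emph{size} is the number of stars, and its \emph{load} is the largest load of a star.

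\begin{definition}[Minimum Load $k$-Star Cover, $\MLkSC$]
Given $k\ge1$, find a star cover of least load among those of size at most $k$. The least load is denoted by $\optmlk$.
\end{definition}

\begin{definition}[Minimum Size Star Cover, $\MSSC$]
Given $T>0$, find a star cover of least size among those of load at most $T$. The least size is denoted by $\optms$.
\end{definition}

Most earlier work concerns the $\ell_1$ norm. Even et al.~\cite{EGK03} and Arkin et al.~\cite{AHL06} gave bicriteria approximations for $F=C$. Gamlath and Grinberg~\cite{GG19} handled arbitrary $F$. They obtained load $O(\optmlk/\eps^2)$ with $(1+\eps)k$ stars, and load $(2+\eps)T$ with $O(\optms/\eps^2)$ stars.

Much less is known when the number of stars must be respected. Ahmadian et al.~\cite{ABB18} gave a PTAS on lines and a quasi-PTAS on trees, while the known ratio for general metrics was $O(k)$. Herold, Kipouridis and Spoerhase~\cite{HKS25a,HKS25b} introduced clustering with a general norm inside each cluster; in their terminology $\MLkSC$ is $(\mathsf{Sym},\mathcal L_\infty)$-Clustering. They extended the ratio $O(k)$ to every monotone symmetric norm, and they report that a ratio $o(k)$ is open already for $\ell_1$. Our main result is a constant ratio for every such norm.

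\begin{theorem}\label{t1}
There is a deterministic $\qp$-time algorithm that, for any instance of $\MLkSC$, returns a star cover of size at most $k$ and load $O(\optmlk)$. The hidden constant is independent of the norm.
\end{theorem}

The same algorithm removes all loss in size from $\MSSC$.

\begin{theorem}\label{t2}
There is a deterministic $\qp$-time algorithm that, for any feasible instance of $\MSSC$, returns a star cover of size at most $\optms$ and load $O(T)$.
\end{theorem}

A maximum of scaled monotone symmetric norms is again such a norm. One can therefore put budgets on polynomially many norms of each star, and violate all of them by only a constant factor. The theorems have two limitations: the running time is slightly superpolynomial, and the constant, which we have not optimized, is very large. We leave open whether polynomial time is possible for every norm.

As a complement, we show that general norms cause a difficulty even when there are no facilities to choose. The configuration LP has integrality gap $\Omega(\log\log n/\log\log\log n)$ on instances with $k=|F|$ collocated facilities.

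Section~\ref{sec:tech} presents our relaxation and derives both theorems from a rounding theorem. Section~\ref{sec:one} rounds the relaxation with $5k/4$ stars, and Section~\ref{sec:two} brings the number down to $k$. Appendix~\ref{app:dp} contains a dynamic program used in both steps, and Appendix~\ref{app:gap} contains the gap instance.

\subsubsection*{Other Related Work}

Bandyapadhyay et al.~\cite{BFG21} gave a $(3+\eps)$-approximation for the $\ell_1$ problem in time exponential in $k$. Chakrabarty and Swamy~\cite{CS19} gave constant approximations when one symmetric norm is applied to all client distances together, or to the vector of machine loads in scheduling. As in their work, we handle a norm by rounding values and multiplicities geometrically.

If all facilities are open and $d$ need not be a metric, $\MLkSC$ becomes the generalized makespan problem. It has a $2$-approximation for $\ell_1$~\cite{LST90} and an $O(\log n)$-approximation in general~\cite{DLR23}. Ayyadevara, Bansal and Prabhu~\cite{ABP23} showed that it is hard to approximate within $\log^{\delta}n$ for some $\delta>0$, even with the same norm on all machines. So Theorem~\ref{t1} needs the triangle inequality, unless NP has randomized quasi-polynomial algorithms.

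\section{Our Results and Techniques}\label{sec:tech}

For a finite multiset $M$ of nonnegative numbers, let $\|M\|$ be the norm of its $|C|$ largest elements, padded with zeros if necessary. This quantity does not decrease when elements are added or increased. It is homogeneous, and $\|M\uplus M'\|\le\|M\|+\|M'\|$. We normalize so that $\|\{1\}\|=1$. Then $\max M\le\|M\|\le n\max M$.

Fix $k$ and a load bound $T>0$. A star cover is \emph{feasible} if it has size at most $k$ and load at most $T$, and $\SC(T,k)$ is the problem of finding one. An \emph{$(a,b)$-approximation} to $\SC(T,k)$ is a star cover of load at most $aT$ and size at most $bk$. We rescale the metric so that
\[T=10^{-7},\qquad\text{and we put}\qquad \tau=1/4000.\]
Our goal is thus load $O(1)$. Let $m$ be the least integer with $100^m\ge2n$, and let $r_t=100^{t-m}$ for the \emph{levels} $t=0,\dots,m$. Let $N$ be the least power of two with $N\ge n$. A distance $a$ \emph{reaches} level $t$ if $t=0$ or $r_t\le500a$.

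\begin{definition}
A \emph{profile} is a vector $p=(p_0,\dots,p_m)$ with entries in $\{0,1,2,4,\dots,N\}$ such that the multiset with $p_t$ copies of $r_t$, for all $t$, has norm at most $1$. Let $u_t$ be the largest value of $p_t$ in a profile. The \emph{pure profile} of level $t$ has $p_t=u_t$ and zeros elsewhere.
\end{definition}

There are at most $(\log_2N+2)^{m+1}=\qp$ profiles, and we list them with the oracle.

\begin{lemma}\label{lem:profile}
\begin{enumerate}
\item If $M$ has at most $n$ elements and $\|M\|\le\tau$, then there is a profile $p$ such that, for every $t$, at most $p_t$ elements of $M$ reach level $t$.
\item We have $u_t\ge1$ for all $t$, and $u_t\ge\min\{N,64u_{t+1}\}$ for $t<m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Replace each $a\in M$ by one copy of $r_t$ for each level $t\ge1$ that it reaches. These copies are bounded by $500a,\,500a/100,\,500a/100^2,\dots$, so the new multiset has norm at most $1000\|M\|\le1/4$. Rounding its nonzero multiplicities up to powers of two at most doubles the norm. Setting $p_0=N$ adds at most $nr_0\le1/2$.

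(b) One copy of $r_t$ has norm at most $1$, and $64u_{t+1}$ copies of $r_t$ have norm at most $64/100$.
\end{proof}

Our relaxation $\sclp(T,k)$ has nonnegative variables $y_i$ for opening facility $i$, $x_{ij}$ for assigning client $j$ to it, and $w_{ip}$ for giving it profile $p$. We write $y(V)=\sum_{i\in V}y_i$.
\begin{align}
\sum_{j:\ d(i,j)\text{ reaches }t}x_{ij}&\le\sum_p p_t\,w_{ip} &&\forall i,t,\label{lp:cap}\\
\sum_p w_{ip}=y_i&\le1 &&\forall i,\\
y(F)&\le k,\\
\sum_i x_{ij}&=1 &&\forall j,\\
x_{ij}&\le y_i &&\forall i,j,\\
x_{ij}&=0 &&\forall i,j\text{ with }d(i,j)>T.
\end{align}
By Lemma~\ref{lem:profile}(a), every feasible cover gives a $0/1$ solution. A linear inequality in $(x,y)$ is \emph{valid} if all feasible covers satisfy it. A \emph{cut} for a point is a valid inequality that the point violates, with encoding length bounded by a fixed polynomial in $n$. We prove two rounding theorems, the second by continuing the algorithm of the first.

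\begin{theorem}\label{thm:one}
Given a solution of $\sclp(T,k)$, one can find in time $\qp$ either a cut for it or an $(O(1),5/4)$-approximation to $\SC(T,k)$.
\end{theorem}

\begin{theorem}\label{thm:two}
Given a solution of $\sclp(T,k)$, one can find in time $\qp$ either a cut for it or an $(O(1),1)$-approximation to $\SC(T,k)$.
\end{theorem}

Both time bounds omit a factor polynomial in the encoding length of the solution.

\begin{proof}[Proof of Theorems~\ref{t1} and~\ref{t2}]
For given $T$ and $k$, consider the polytope defined by $\sclp(T,k)$ and all valid inequalities of the allowed encoding length. Run the ellipsoid method to test whether it is empty~\cite[Section~6.4]{GLS88}. If a queried point violates $\sclp(T,k)$, return a violated constraint. Otherwise apply Theorem~\ref{thm:two}, and either return the cut or stop with the cover. Within time $\qp$ we obtain an $(O(1),1)$-approximation or conclude that the polytope is empty. The latter is impossible if a feasible cover exists.

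For Theorem~\ref{t2}, try $k=1,2,\dots$ and return the first cover found. For Theorem~\ref{t1}, first check directly whether load zero is possible. If it is not, the longest distance $D$ in an optimal cover satisfies $0<D\le\optmlk\le nD$. So one of the positive values $2^a d(i,j)$, with $0\le a\le\lceil\log_2n\rceil$, lies in $[\optmlk,2\optmlk]$. Try these values of $T$ in increasing order and return the first cover found.
\end{proof}

This use of the ellipsoid method is the round-or-cut framework~\cite{CFLP00,ASS17,CN18}. As in Anegg et al.~\cite{AAKZ20}, our cuts are certified by the failure of an auxiliary search.

The main obstacle is that one facility may be able to serve $u_t$ clients at distance $r_t$ for many levels $t$ simultaneously, while the norm dictates which sets of levels can be combined. If we sample profiles from $w$, any given level is likely to be served, but some levels will fail. The instance of Appendix~\ref{app:gap} shows that no rounding can avoid this.

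To locate the problem, we choose a set of facilities and cluster it hierarchically. Where clusters merge, failures are affordable. Each costs $O(1)$ extra profiles in expectation, and a subtree has fewer merges than facilities. The remaining nodes form chains, along which one cluster stays far from all others. A chain may be too long to repair in this way, but it looks like a tree to nearby clients, so dynamic programming applies. We measure by a linear function how far a cover departs from this tree structure. For each subtree, either the dynamic program succeeds with $O(1)$ profiles per facility on average, or the linear function gives a cut. A stopping-time argument then turns these averages into a bound for every facility.

For Theorem~\ref{thm:two} we must close some facilities. The clients of one closed facility may need many others to absorb them. We give a constant approximation for the largest number of facilities that can be closed together. A constant number of rounds then closes enough of them, or exposes a second kind of cut.

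\section{$(O(1),5/4)$-approximation to $\SC(T,k)$}\label{sec:one}

This section proves Theorem~\ref{thm:one}. The tools of its first two subsections are used again in Section~\ref{sec:two}.

\subsection{Hierarchical clustering}

Let $\varnothing\ne A\subseteq S\subseteq F$, and call the elements of $A$ \emph{anchors}. We use the standard construction of nested nets. Put $Q_{-1}=A$. For $t=0,\dots,m$, let $Q_t$ be a maximal subset of $Q_{t-1}$ with pairwise distances greater than $r_t$, and link each point of $Q_{t-1}$ to a nearest point of $Q_t$. A \emph{cluster} of level $t$ is the set of anchors whose links lead to a given point of $Q_t$. The same set can be a cluster at several consecutive levels.

For any point $z$ let $\alpha(z)$ be a nearest anchor, with $\alpha(z)=z$ for $z\in A$. A \emph{node} is a pair $v=(K,t)$, where $K$ is a cluster of level $t$. It \emph{contains} the facilities $s\in S$ with $\alpha(s)\in K$ and $d(s,A)\le r_t$, and $|v|$ denotes their number. The parent of $(K,t)$ is the node of level $t+1$ whose cluster includes $K$. We attach each facility as a leaf to the lowest node containing it, and ignore facilities contained in no node. The resulting forest is the \emph{hierarchy of $(S,A)$}. ``Below $v$'' always includes $v$ itself.

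\begin{definition}
A node $(K,t)$ is a \emph{chain node} if $K$ is a cluster at each of the levels $t-1$, $t$ and $t+1$. All other nodes are \emph{junctions}.
\end{definition}

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item At level $t$, clusters have diameter at most $3r_t$, and the facilities of a node have diameter at most $5r_t$.
\item If $(K,t)$ is a chain node, then $K$ has diameter at most $3r_{t-1}$, and all other anchors are at distance more than $40r_t$ from $K$.
\item At most $2|v|$ distinct clusters and at most $4|v|$ junctions occur below a node $v$. There are at most $4|A|$ junctions in total.
\end{enumerate}
\end{lemma}
\begin{proof}
An anchor is within $r_0+\dots+r_t\le1.5r_t$ of the point of $Q_t$ to which its links lead. This gives (a) and the first part of (b).

Let $c\in Q_t$ define the cluster of a chain node $(K,t)$. Since $K$ is unchanged at level $t+1$, we have $c\in Q_{t+1}$, and every other $c'\in Q_t$ is linked to some $c''\ne c$. Hence $r_{t+1}<d(c,c'')\le2d(c,c')$. So $d(c,c')>50r_t$, and (b) follows.

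The clusters form a laminar family, so any set of $q$ anchors includes at most $2q$ of them. Each cluster gives at most two junctions, at its first and last level. This proves (c).
\end{proof}

A point is \emph{near} a node of level $t$ if it is within $10r_t$ of every facility in that node. By Lemma~\ref{lem:tree}(a), it is then also near all ancestors of the node.

\subsection{Placements}

A \emph{placement} gives each facility of the hierarchy a multiset of profiles. Its \emph{size} is the total number of profiles, and its \emph{congestion} is the largest number at one facility. Its \emph{supply} at a node of level $t$ is the sum of $p_t$ over the profiles at facilities in that node. A \emph{fractional placement} has nonnegative weights in place of multiplicities.

Suppose that nodes have nonnegative integer \emph{demands}. A placement \emph{meets} them if every unit of demand can be sent to its own node or to an ancestor, so that no node receives more than its supply. It meets the demands \emph{below $U$} if this holds within the subtree of $U$, taken on its own.

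\begin{lemma}\label{lem:load}
Suppose that each point of a multiset is assigned to a node that it is near, and creates one unit of demand there. Given a placement of congestion $\beta$ that meets these demands, we can assign the points to $S$ with all loads at most $10\beta$.
\end{lemma}
\begin{proof}
Match the points to units of supply. A unit of level $t$ is a copy of $r_t$ in a profile at some facility, and its point is within $10r_t$ of that facility. So each profile accounts for load at most $10$.
\end{proof}

The next lemma is used only to prove that small placements exist, so the algorithm stays deterministic.

\begin{lemma}[Sampling]\label{lem:sample}
Let $U$ be a node, and consider a fractional placement on $U$ of total weight $\mu$. Let $\mathcal V$ be a set of nodes below $U$, where each $v=(K,t)\in\mathcal V$ has supply at least $D_v\ge0$. Then there is a placement on $U$ with supply at least $\lceil D_v/2\rceil$ at each $v\in\mathcal V$ and with size at most
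\[\mu+\sum_{v=(K,t)\in\mathcal V}\min\{2,\ 21u_t/D_v\},\]
where $u_t/0=\infty$.
\end{lemma}
\begin{proof}
Split the weights into pieces of at most $1$, and select each piece independently with probability equal to its weight. The supply at $v$ is a sum of independent terms in $[0,u_t]$ with mean at least $D_v$. Put $q=D_v/u_t$. By the Chernoff bound, the supply is less than $D_v/2$ with probability at most $e^{-q/8}$. In that event, add $\lceil q/2\rceil$ pure profiles of level $t$ at a facility in $v$. The expected number added is at most $(1+q/2)e^{-q/8}\le\min\{2,21/q\}$. Some outcome is no larger than the expectation, and its supplies are integers.
\end{proof}

A \emph{job} is a positive integer demand at a single node. The following lemma is proved in Appendix~\ref{app:dp}.

\begin{lemma}[Dynamic programming]\label{lem:dp}
Let $U$ be a node, let jobs of total demand $n^{O(1)}$ be given below $U$, and let $\beta,q,\ell\le n^{O(1)}$ be integers. There is an $\qp$-time algorithm that either fails, or returns $\ell$ jobs and a placement of congestion at most $2\beta$ and size at most $2q$ that meets their demands below $U$. It does not fail if some placement of congestion at most $\beta$ and size at most $q$ meets the demands of some $\ell$ jobs below $U$.
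\end{lemma}

Our last tool converts bounds on size into a bound on congestion. The proof follows the stopping-time decomposition of Calder\'on and Zygmund~\cite{CZ52}.

\begin{lemma}[Balancing]\label{lem:balance}
Fix the demands and a positive integer $\beta$. Suppose that for every node $U$ we have a placement $\Pi_U$ on $U$ of size at most $\beta|U|$ that meets the demands below $U$. Then we can find, in polynomial time, a placement of congestion at most $4\beta$ that meets all demands.
\end{lemma}
\begin{proof}
For the moment, allow a profile to be attached to any vertex (node or leaf) of the forest. It then contributes supply at that vertex and at its ancestors. For each node $U$ we construct, by induction, a list $L_U$ of profiles attached below $U$ such that:
\begin{enumerate}[label=(\roman*)]
\item $|L_U|\le2\beta|U|$;
\item at most $4\beta|v|$ profiles are attached below any vertex $v$;
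\item $L_U$ meets the demands below $U$.
\end{enumerate}
For a leaf $v$ we put $|v|=1$ and let $L_v$ be empty.

Call a vertex $v$ below $U$ \emph{crowded} if $\Pi_U$ puts more than $2\beta|v|$ profiles on its facilities. Let $v_1,\dots,v_q$ be the maximal crowded vertices. They are strictly below $U$, and $\sum_a|v_a|\le|U|/2$. Move the profiles of $\Pi_U$ that lie in $v_a$ to the parent of $v_a$, and leave the others at their facilities. Then add all the lists $L_{v_a}$. This defines $L_U$.

Its length is at most $\beta|U|+2\beta\sum_a|v_a|$, which gives (i). Below any $v_a$, properties (ii) and (iii) hold by induction. Any other vertex $v$ is not crowded. Below it lie at most $2\beta|v|$ profiles of $\Pi_U$ and, by (i), at most $2\beta|v|$ profiles of the lists $L_{v_a}$. This gives (ii). The demand at such a vertex is sent only to nodes outside the subtrees of the $v_a$, and there the supply from $\Pi_U$ is unchanged. This gives (iii).

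Now take the lists of the roots and process the vertices from the bottom up. Give each profile attached at $v$ to a facility in $v$ that holds fewer than $4\beta$ profiles so far. Such a facility exists by (ii), and no supply decreases.
\end{proof}

\subsection{Filtering and choosing the facilities}

Let $(x,y,w)$ be a solution of $\sclp(T,k)$. We begin with the usual filtering and clustering of clients~\cite{LV92,CGTS02}. Let $R_j$ be the least radius such that the facilities within distance $R_j$ of client $j$ serve at least $4/5$ of it. Then $R_j\le T$, and the facilities at distance at least $R_j$ serve at least $1/5$ of $j$.

Scan the clients in nondecreasing order of $R_j$, and select $j$ if no previously selected client is within $4R_j$ of it. For each selected client take a nearest facility and call it a \emph{hub}. Let $H$ be the set of hubs. For any point $z$ let $h(z)$ be a nearest hub. The \emph{cell} of a hub $h$ is $V_h=\{i\in F:h(i)=h\}$. Put $\rho_j=d(j,H)$.

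Let $a\ne a'$ be selected clients. A facility within $R_a$ of $a$ is within $2R_a$ of the hub of $a$. Its distance from the hub of $a'$ is at least $d(a,a')-R_a-R_{a'}>2R_a$. So the hubs are at positive distances from each other, and the cell of the hub of $a$ contains all facilities within $R_a$ of $a$. Also, every client $j$ is within $4R_j$ of a selected client $a$ with $R_a\le R_j$. Therefore
\begin{equation}\label{eq:filter}
y(V_h)\ge4/5\quad(h\in H),\qquad \rho_j\le5R_j\quad(j\in C).
\end{equation}

Order each cell $V_h=\{i_1,i_2,\dots\}$ by distance from $h=i_1$, and let $S$ consist of the first
\[1+\big\lfloor(y(V_h)-1)^+/2\big\rfloor\]
facilities of each cell, where $a^+=\max\{a,0\}$. This number is at most $\max\{1,y(V_h)\}$, so $|S|\le5k/4$. Within each cell define $\pi(i_a)=i_b$, where $b=1+\lfloor y(\{i_1,\dots,i_{a-1}\})/4\rfloor$. Then $b\le a$. Also $i_b\in S$, since $z/4\le(z-1)/2$ for $z\ge4$. We have obtained a map $\pi:F\to S$ with
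\begin{equation}\label{eq:pi}
d(\pi(i),h(i))\le d(i,H)\quad(i\in F),\qquad y(\pi^{-1}(s))\le5\quad(s\in S).
\end{equation}
Since $d(i,H)\le d(i,j)+\rho_j$, every facility $i$ and client $j$ satisfy
\begin{equation}\label{eq:move}
d(\pi(i),h(j))\le2d(i,H)+d(i,j)+\rho_j\le3d(i,j)+3\rho_j.
\end{equation}

\subsection{Rerouting}

For the rest of this section we use the hierarchy of $(S,S)$, in which a node $(K,t)$ contains exactly the facilities of $K$. Let $t_j$ be the least level with $\rho_j\le r_{t_j}$. The \emph{home} of client $j$ is the node of level $t_j$ that contains $h(j)$. Every client is near its home.

We consider only pairs $(i,j)$ with $d(i,j)\le T$. Such a pair is \emph{long} if $\rho_j\le5d(i,j)$, and \emph{short} otherwise. By \eqref{eq:filter}, the long pairs of each client have total $x$-value at least $1/5$. Let $t\ge t_j$ be the least level with $d(\pi(i),h(j))\le4r_t$; it exists by \eqref{eq:move}. The \emph{target} of $(i,j)$ is the node of level $t$ that contains $\pi(i)$.

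\begin{lemma}\label{lem:target}
Let $(i,j)$ have target $v$ of level $t$.
\begin{enumerate}
\item The client $j$ is near $v$. If the pair is long, then $d(i,j)$ reaches level $t$.
\item If $v$ is a chain node, then it is the home of $j$.
\item Suppose that the home of $j$ is a chain node $(K,t_j)$. If $\pi(i)\in K$, then $v$ is this home. Otherwise the pair is long, $v$ is a junction, and every client whose home is a chain node with cluster $K$ is near $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Every facility in $v$ is within $\rho_j+4r_t+3r_t\le8r_t$ of $j$. Let the pair be long and let $t\ge1$. If $t=t_j$, then $r_{t-1}<\rho_j\le5d(i,j)$. If $t>t_j$, then $4r_{t-1}<18d(i,j)$ by \eqref{eq:move}. In both cases $r_t\le500d(i,j)$.

(b) By Lemma~\ref{lem:tree}(b), $h(j)$ lies in $v$ and $d(\pi(i),h(j))\le3r_{t-1}$. The minimality of $t$ forces $t=t_j$.

(c) The first claim follows from the bound on the diameter of $K$. Now let $\pi(i)\notin K$. Then $d(\pi(i),h(j))>40r_{t'}$ for every chain node $(K,t')$, and in particular $t'<t$. For a short pair, \eqref{eq:move} would bound this distance by $3.6r_{t_j}$, so the pair is long. The target is not the home, so it is a junction by (b). A client with home $(K,t')$ is within $4r_{t'}$ of $h(j)$, and hence within $4r_{t'}+7r_t\le10r_t$ of every facility in $v$.
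\end{proof}

Let $D_v$ be the sum of $x_{ij}$ over the long pairs with target $v$. Moving each weight $w_{ip}$ from $i$ to $\pi(i)$ gives a fractional placement $\bar w$. By \eqref{eq:pi} it has weight at most $5$ at each facility. By Lemma~\ref{lem:target}(a) and \eqref{lp:cap}, its supply at every node $v$ is at least $D_v$.

For a chain node $v$, let $G_v$ be the set of clients with home $v$. Lemma~\ref{lem:target}(b) gives $D_v\le|G_v|$. For a cluster $K$, let $G_K$ be the union of the sets $G_v$ over its chain nodes. Define a linear function $e_K$ and an integer $E_K$ by
\[e_K(x')=\sum_{j\in G_K}\ \sum_{i:\,\pi(i)\notin K}x'_{ij},\qquad E_K=\max\{1,\lceil e_K(x)\rceil\}.\]
Thus $e_K(x)$ is the amount of $G_K$ that the LP serves outside $K$. By Lemma~\ref{lem:target}(c), we are free to choose which clients of $G_K$ use this outside capacity. We choose them as follows.

\begin{definition}
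A chain node $v=(K,t)$ is \emph{low} if $u_t\ge E_K$, and \emph{high} otherwise. It is \emph{exported} if $D_v<|G_v|/10$, or if it is high and $|G_v|\le\sqrt{u_tE_K}$. Otherwise it is \emph{kept}.
\end{definition}

\begin{lemma}\label{lem:export}
For every cluster $K$, the sum of $|G_v|$ over its exported nodes is at most $13e_K(x)$, and the sum of $u_t/D_v$ over its kept high nodes $v=(K,t)$ is at most $12$.
\end{lemma}
\begin{proof}
Suppose that $D_v<|G_v|/10$. The long pairs of clients in $G_v$ have value at least $|G_v|/5$, and those with $\pi(i)\in K$ are counted in $D_v$. So $G_v$ contributes at least $|G_v|/10$ to $e_K(x)$. These nodes therefore account for at most $10e_K(x)$ clients.

At a high node we have $u_t<E_K\le N$. By Lemma~\ref{lem:profile}(b), the sum of $\sqrt{u_t/E_K}$ over the high nodes of $K$ is at most $1+1/8+1/64+\dots=8/7$. If a high node exists, then $E_K\ge2$, and so $E_K\le2e_K(x)$. Hence the remaining exported nodes account for at most $3e_K(x)$ clients.

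A kept high node has $D_v\ge|G_v|/10>\sqrt{u_tE_K}/10$. So the second sum is at most $80/7<12$.
\end{proof}

Set the demand $a_v=\lceil D_v/2\rceil$ at junctions and kept nodes, and $a_v=0$ at exported nodes.

\begin{lemma}\label{lem:assign}
We can assign every client to a node that it is near, so that each node $v$ receives at most $26a_v$ clients.
\end{lemma}
\begin{proof}
By integrality of flows, it suffices to give a fractional assignment. If $v$ is kept, assign $G_v$ to $v$; here $|G_v|\le10D_v\le20a_v$.

If the home of $j$ is a junction, spread $j$ over the targets of its long pairs, in proportion to their $x$-values. These targets are junctions by Lemma~\ref{lem:target}(b), and the pair $(i,j)$ carries at most $5x_{ij}$.

Finally, spread each client of an exported node of $K$ over the targets of all pairs counted in $e_K(x)$, again in proportion to their $x$-values. By Lemma~\ref{lem:target}(c), these pairs are long, their targets are junctions, and the client is near them. By Lemma~\ref{lem:export}, the pair $(i,j)$ carries at most $13x_{ij}$ in total.

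The home of $j$ determines the only rule, and the only cluster, for which $(i,j)$ can be used. So a junction $v$ receives at most $13D_v\le26a_v$.
\end{proof}

\subsection{Finding a placement or a cut}

For a node $U$, define the linear function
\[\Phi_U(x',y')=y'(\pi^{-1}(U))+\sum_{K}\frac{e_K(x')}{E_K},\]
where $K$ ranges over the distinct clusters below $U$. By \eqref{eq:pi} and Lemma~\ref{lem:tree}(c), we have $\Phi_U(x,y)\le7|U|$.

\begin{lemma}\label{lem:key}
If some feasible cover $(x',y')$ has $\Phi_U(x',y')\le8|U|$, then a placement of size at most $600|U|$ meets the demands $a_v$ below $U$.
\end{lemma}
\begin{proof}
All nodes in this proof are below $U$. Call a chain node $v=(K,t)$ \emph{spoiled} if the cover serves some $j\in G_v$ by a short pair $(i,j)$. In that case $\pi(i)\in K$ by Lemma~\ref{lem:target}(c). Moreover $|d(i,H)-\rho_j|<\rho_j/5$, so $\rho_j$ lies between $\frac56d(i,H)$ and $\frac54d(i,H)$. For a given $i$ this leaves at most two values of $t=t_j$, and $v$ is determined by $t$ and $\pi(i)$. The cover opens at most $8|U|$ facilities of $\pi^{-1}(U)$. So at most $16|U|$ nodes are spoiled.

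Apply Lemma~\ref{lem:sample} to the restriction of $\bar w$ to $U$, and to the set of all junctions, spoiled nodes and kept high nodes. This meets the demands of these nodes. By Lemmas~\ref{lem:tree}(c) and~\ref{lem:export}, the number of profiles used is at most
\[5|U|+2\cdot4|U|+2\cdot16|U|+21\cdot12\cdot2|U|=549|U|.\]

All other demands are at low chain nodes that are not spoiled. To meet them we add two sets of profiles. First, for each facility $i\in\pi^{-1}(U)$ opened by the cover, put at $\pi(i)$ the profile that Lemma~\ref{lem:profile}(a) gives for its star. Second, for each cluster $K$ that has a low node, take the highest such node $(K,t^*)$ below $U$, and put $\lceil e_K(x')/E_K\rceil$ pure profiles of level $t^*$ at a facility of $K$. These two steps use at most $\Phi_U(x',y')+2|U|\le10|U|$ profiles.

Let $v=(K,t)$ be low and not spoiled. Since $a_v\le|G_v|$, it suffices to find one unit of supply for each $j\in G_v$. The cover serves $j$ by a long pair $(i,j)$. If $\pi(i)\in K$, then the target of the pair is $v$, and $d(i,j)$ reaches level $t$. The profile of the star of $i$ therefore supplies a separate unit at $v$ for each such client. The other clients, over all such nodes of $K$, number at most $e_K(x')$. We send their units to $(K,t^*)$, where the pure profiles supply at least $e_K(x')$ because $u_{t^*}\ge E_K$.
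\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
For each node $U$, apply Lemma~\ref{lem:dp} with $\beta=q=600|U|$. The jobs are the positive demands $a_v$ below $U$, and we ask for all of them.

If the algorithm fails for some $U$, then by Lemma~\ref{lem:key} the inequality $\Phi_U\ge8|U|$ is valid. The point $(x,y)$ violates it, and each of its coefficients is $0$, $1$ or $1/E_K$ for an integer $E_K\le n$. So it is a cut.

Otherwise Lemma~\ref{lem:balance}, with $\beta=1200$, gives a placement of congestion at most $4800$ that meets all demands. Take $26$ copies of it. By Lemmas~\ref{lem:assign} and~\ref{lem:load}, we can assign all clients to $S$ with load $O(1)=O(T)$.
\end{proof}

\section{$(O(1),1)$-approximation to $\SC(T,k)$}\label{sec:two}

Suppose that the algorithm of Section~\ref{sec:one} has assigned all clients to $S$ with load $O(1)$. If $|S|\le k$ we are done, so assume that $|S|>k$. Put
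\[Y=\sum_{h\in H}(y(V_h)-1)^+,\qquad Z=\sum_{h\in H}(1-y(V_h))^+.\]
Then $|H|+Y-Z=y(F)\le k<|S|\le|H|+Y/2$. It follows that $Y<2Z$ and
\begin{equation}\label{eq:Z}
|S|-k\le Z,\qquad k-|H|<Z.
\end{equation}
It therefore suffices to close at least $Z$ hubs. Since $Z>0$ and $y(F)\ge1$, there are at least two hubs. Let $\Delta_h>0$ be the distance from a hub $h$ to the nearest other hub.

\subsection{Closable hubs}

We first arrange that every closed hub has an open hub nearby. The next lemma uses the rewiring of the nearest-neighbour forest found in Byrka et al.~\cite{BFRS15}.

\begin{lemma}\label{lem:colour}
We can colour the hubs with two colours, and give each hub $h$ a hub $\mate(h)$ of the opposite colour, so that $d(h,\mate(h))\le2\Delta_h$ and every hub is the mate of at most two others.
\end{lemma}
\begin{proof}
Order the unordered pairs of hubs by distance, breaking ties in a fixed way. Let $P(h)$ be the first pair containing $h$. For each hub $g$, list the hubs $h_1,h_2,\dots$ with $P(h_a)=\{h_a,g\}$ in the order of these pairs. Put $\mate(h_1)=g$, and $\mate(h_a)=h_{a-1}$ for $a>1$. The distance bound follows from the triangle inequality. A hub can be the mate only of the head of its own list and of its successor in another list.

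The pair $P(\mate(h))$ never comes after $P(h)$. So $P$ is constant on each cycle of the map $\mate$, and all cycles have length two. The graph of the map is therefore bipartite.
\end{proof}

The \emph{core} of a hub $c$ is $J_c=\{j\in C:d(j,c)\le\Delta_c/4\}$. The cores are pairwise disjoint.

\begin{definition}
Let $X$ be a set of hubs of one colour, and let $B$ be the set of all hubs of the other colour. We call $X$ \emph{$\lambda$-closable} if $|J_c|$ copies of each point $c\in X$ can be assigned to $B$ with all loads at most $\lambda$.
\end{definition}

Within one colour, the union of a $\lambda$-closable set and a $\lambda'$-closable set is $(\lambda+\lambda')$-closable. Whenever we compute a closable set, we also compute its assignment.

\begin{lemma}\label{lem:close}
Given an $O(1)$-closable set $X$, we can assign all clients to $S\setminus X$ with load $O(1)$.
\end{lemma}
\begin{proof}
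For $c\in X$, let the clients of $J_c$ follow the copies of $c$. A hub $b\in B$ has $d(b,c)\ge\Delta_c$, so $d(b,j)\le\frac54d(b,c)$ for $j\in J_c$. Move every remaining client $j$ of $c$ to $\mate(c)$. Its new distance is at most $d(j,c)+2\Delta_c\le9d(j,c)$, and each hub receives such clients from at most two stars.
\end{proof}

Next we show that if a feasible cover leaves many cells empty, then many hubs are closable. The \emph{surplus} of a cover is the number of its facilities minus the number of cells in which it opens a facility.

\begin{lemma}\label{lem:structure}
Let $W$ be a nonempty set of hubs of one colour. Suppose that a feasible cover opens no facility in their cells and has surplus at most $14|W|$. Then $W$ has a $\tau$-closable subset of size at least $|W|/2$.
\end{lemma}
\begin{proof}
We map each facility $i$ of the cover to a hub $g(i)$. In each cell that has open facilities, map one of them to the hub of the cell. Process the remaining ones in any order, and map each to the nearest hub of $W$ that has received fewer than $28$ so far. At most $|W|/2$ hubs receive $28$ facilities. Let $X$ consist of the other hubs of $W$.

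Put $g'(i)=g(i)$ if $g(i)\in B$, and $g'(i)=\mate(g(i))$ otherwise. Every hub of $B$ has at most $1+2\cdot28=57$ preimages under $g'$.

Let $c\in X$ and let $i$ be open. By construction $d(i,g(i))\le d(i,c)$. The hubs $h(i)$ and $c$ are distinct, and both are within $d(i,c)$ of $i$. Hence $\Delta_c$ and $\Delta_{g(i)}$ are at most $2d(i,c)$. If the cover assigns $j\in J_c$ to $i$, then $d(i,j)\ge d(i,c)-\Delta_c/4\ge d(i,c)/2$, and so
\[d(g'(i),c)\le2\Delta_{g(i)}+2d(i,c)\le6d(i,c)\le12d(i,j).\]
Assign the copy of $c$ that corresponds to $j$ to $g'(i)$. All loads are then at most $57\cdot12\,T\le\tau$.
\end{proof}

\subsection{Finding many closable hubs}

\begin{lemma}\label{lem:max}
Let $I$ be a set of hubs of one colour, and let $\omega$ be the largest size of a $\tau$-closable subset of $I$. In time $\qp$ we can find an $O(1)$-closable subset of $I$ of size at least $\omega/10$.
\end{lemma}
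\begin{proof}
Hubs with empty cores can be added to any closable set, so assume that there are none. We compute three sets $X_0,X_1,X_2$ and return the largest.

\medskip\noindent\emph{Disjoint balls.}
For $b\in B$ and $c\in I$, let $\gamma(b,c)$ be the largest number, at most $n$, of copies of $d(b,c)$ that have norm at most $\tau$. Let $\sigma_c$ be the least radius for which the ball $B_c=\{b\in B:d(b,c)\le\sigma_c\}$ satisfies
\[\sum_{b\in B_c}\gamma(b,c)\ge|J_c|/2.\]
If there is no such radius, then $c$ is in no $\tau$-closable set and we discard it. Otherwise $\sigma_c\le\tau$. We may assume that some hub remains.

Scan the hubs in nondecreasing order of $\sigma_c$, and put $c$ into $X_0$ if $B_c$ is disjoint from the balls already chosen. The set $X_0$ is $2\tau$-closable, because each $b\in B_c$ can take $2\gamma(b,c)$ copies of $c$. Form $A$ by taking one hub from each chosen ball. Every $B_c$ meets a chosen ball of radius at most $\sigma_c$. Therefore
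\begin{equation}\label{eq:anchors}
|A|=|X_0|,\qquad d(c,A)\le3\sigma_c\quad(c\in I).
\end{equation}
We now work in the hierarchy of $(B,A)$. Let the home of $c$ be the node that contains $\alpha(c)$ at the least level $t$ with $d(c,A)\le r_t$. Then $c$ is near its home.

Fix a $\tau$-closable set $X^*\subseteq I$ of size $\omega$, together with its assignment. Lemma~\ref{lem:profile}(a) gives a profile for each $b\in B$, and hence a placement of congestion $1$. By the choice of $\sigma_c$, more than half of the copies of each $c\in X^*$ go to hubs $b$ with $d(b,c)\ge\sigma_c$. For such a copy, let $t$ be the least level with $4d(b,c)\le r_t$. Then $d(b,c)$ reaches level $t$. By \eqref{eq:anchors},
\[d(c,A)\le3d(b,c)\le r_t,\qquad d(b,A)\le4d(b,c)\le r_t,\qquad d(\alpha(b),\alpha(c))\le8d(b,c)\le2r_t.\]
So $b$ lies in a node $v$ of level $t$, and $c$ is near $v$. Send the copy to $v$. No node receives more than its supply. If $v$ is a chain node, then it contains $\alpha(c)$ by Lemma~\ref{lem:tree}(b), so it is the home of $c$ or an ancestor of that home.

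Each $c\in X^*$ thus sends at least $|J_c|/4$ copies to chain nodes, or at least $|J_c|/4$ copies to junctions. One of these alternatives holds for at least $\omega/2$ hubs.

\medskip\noindent\emph{Chain nodes.}
For each $c\in I$, create a job of demand $\lceil|J_c|/4\rceil$ at its home. In each tree of the hierarchy, apply Lemma~\ref{lem:dp} with $\beta=1$, $q=n$, and the largest $\ell$ for which it succeeds. Let $X_1$ be the set of hubs whose jobs are returned. By Lemma~\ref{lem:load}, applied to four copies of the returned placement, $X_1$ is $O(1)$-closable. If the first alternative holds for $\omega/2$ hubs, then $|X_1|\ge\omega/2$.

\medskip\noindent\emph{Junctions.}
Solve the following linear program. Its variables are a fractional placement with weight at most $1$ at each facility, and an amount $\xi_{cv}\ge0$ for each $c\in I$ and each junction $v$ that $c$ is near. Here $D_v$ denotes the supply of the fractional placement at $v$.
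\[\text{Maximize }\sum_{c}\frac{4}{|J_c|}\sum_v\xi_{cv}\quad\text{subject to}\quad\sum_v\xi_{cv}\le\frac{|J_c|}4\ \ \forall c,\qquad\sum_c\xi_{cv}\le D_v\ \ \forall v.\]
If the second alternative holds for $\omega/2$ hubs, then the optimum is at least $\omega/2$.

Fix an optimal fractional placement, and choose an optimal vertex $\xi$ of the remaining program. Consider the bipartite graph of the positive entries of $\xi$. No component contains two hubs whose constraints are slack. Indeed, we could otherwise perturb $\xi$ in both directions, with alternating signs, along a path between them. Every component with an edge contains a junction, so at most $4|A|$ hubs satisfy $0<\sum_v\xi_{cv}<|J_c|/4$. Let $X_2$ be the set of hubs whose constraints are tight. Under the second alternative,
\[|X_2|\ge\omega/2-4|X_0|,\qquad\text{and so}\qquad\max\{|X_0|,|X_2|\}\ge\omega/10.\]

It remains to show that $X_2$ is always $O(1)$-closable. Put demand $\lceil D_v/2\rceil$ at each junction $v$. By Lemmas~\ref{lem:sample} and~\ref{lem:tree}(c), the demands below any node $U$ are met by a placement of size at most $9|U|$. Lemmas~\ref{lem:dp} and~\ref{lem:balance} therefore find a placement of congestion at most $72$ that meets all demands. The flow $4\xi$ sends $|J_c|$ units from each $c\in X_2$, and at most $8\lceil D_v/2\rceil$ units to each junction $v$. Replace it by an integral flow from $X_2$ with the same bounds, and apply Lemma~\ref{lem:load} to eight copies of the placement.
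\end{proof}

\subsection{Finishing the algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Run the algorithm of Theorem~\ref{thm:one}. We may assume that it returns no cut and that $|S|>k$. We maintain one set of hubs for each colour, both initially empty. While both sets have fewer than $Z$ elements, apply Lemma~\ref{lem:max}, for each colour, to the hubs of that colour not yet in its set. If one of the two calls returns at least $Z/80$ hubs, add them to the corresponding set and repeat.

Suppose that one of the sets reaches size at least $Z$. It is a union of at most $80$ sets from Lemma~\ref{lem:max}, so it is $O(1)$-closable. By Lemma~\ref{lem:close} and \eqref{eq:Z}, we obtain a cover of load $O(1)=O(T)$ and size at most $k$.

Otherwise, at some point both calls return fewer than $Z/80$ hubs. Let $X$ be the union of the two sets at that point, so that $|X|<2Z$. Let $H'=\{h\in H\setminus X:y(V_h)<1\}$. We claim that
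\begin{equation}\label{eq:cut}
\sum_{h\in H'}\big(1-y'(V_h)\big)\le\lfloor Z/2\rfloor
\end{equation}
is a cut, as an inequality in $y'$. At $y'=y$, the left side is at least $Z-|X|/5>3Z/5$ by \eqref{eq:filter}. So our point violates it.

Suppose that a feasible cover violates \eqref{eq:cut}. Let $W'$ be the set of hubs outside $X$ in whose cells it opens nothing. Only these cells contribute positive terms, so $|W'|>Z/2$. By \eqref{eq:Z}, the surplus of the cover is at most
\[k-|H|+|X|+|W'|<3Z+|W'|<7|W'|.\]
The larger colour class $W$ of $W'$ has $|W|>Z/4$, and the surplus is at most $14|W|$. By Lemma~\ref{lem:structure}, $W$ has a $\tau$-closable subset of more than $Z/8$ hubs. Lemma~\ref{lem:max} would then have returned more than $Z/80$ hubs, a contradiction. Hence \eqref{eq:cut} is valid.
\end{proof}

\appendix

\section{Dynamic programming}\label{app:dp}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
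Let $\Gamma$ be the total demand of the jobs; we may assume that $\Gamma\ge1$. Replace each facility below $U$ by $\beta$ slots, each of which holds one profile or nothing. Combine the slots of a facility, and the children of a node, by balanced binary trees of \emph{merges}. Every path from a slot to $U$ passes through at most $D=O(\log^2n)$ merges.

Put $\eps=1/(2D+2)$, so that $(1+\eps)^{D+1}\le2$. To \emph{round} a number $a$ means to replace it by the largest element of $\{0,1,1+\eps,(1+\eps)^2,\dots\}$ that is at most $\min\{a,\Gamma\}$. There are $O(\log^3n)$ possible results.

A \emph{state} consists of three counters and a vector $z=(z_0,\dots,z_m)$ of rounded numbers. The counters record the profiles used (at most $q$), the jobs accepted, and the units of demand still waiting. We compute all reachable states from the bottom up, keeping one witness for each.
\begin{itemize}[itemsep=0pt]
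\item At a slot, choose a profile $p$ and let $z$ be its rounding, or choose nothing and let $z=0$.
\item At a merge, add two states and round the sum of their vectors.
\item At a node of level $t$, after merging its children, choose a number $a$ and accept the $a$ smallest jobs at this node. Add their demands to the waiting units. Then remove $\lfloor2z_t\rfloor$ waiting units, or all of them if there are fewer.
\end{itemize}
The algorithm succeeds if some state at $U$ has $\ell$ accepted jobs and no waiting units. There are $n^{O(1)}\cdot O(\log^3n)^{m+1}=\qp$ states, which gives the running time.

Let $s$ be the true supply of the chosen profiles at a node of level $t$. Every nonzero number that we round is at least $1$. So each rounding loses a factor of at most $1+\eps$, apart from the truncation at $\Gamma$. Since $s$ and $\Gamma$ are integers, it follows that
\[\min\{s,\Gamma\}\le\lfloor2z_t\rfloor\le2s.\]
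By the second inequality, two copies of the placement of a successful witness meet the demands of its accepted jobs.

Conversely, suppose that a placement of congestion at most $\beta$ and size at most $q$ meets the demands of $\ell$ jobs. We may assume that at each node these are the smallest jobs. All units waiting at a node can use the same ancestors, so it is optimal to serve as many of them there as possible. By the first inequality, the corresponding choices lead to a successful state.
\end{proof}

\section{Hard instances}\label{app:gap}

The \emph{configuration LP} for $\SC(T,k)$ puts nonnegative weights on the stars of load at most $T$. The weight is at most $1$ at each facility and at most $k$ in total, and the stars containing any given client have total weight $1$. Its integrality gap is the ratio between $\optmlk$ and the least $T$ for which it is feasible.

\begin{theorem}
The configuration LP has integrality gap $\Omega(\log\log n/\log\log\log n)$, even on the line with $k=|F|$ collocated facilities.
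\end{theorem}

The idea of adding up top norms at widely separated scales is taken from~\cite{ABP23}. We also use the following theorem of Alon, Frankl and Lov\'asz~\cite{AFL86}. If the $r$-subsets of a set with at least $qr+(c-1)(q-1)$ elements are coloured with $c$ colours, then some $q$ pairwise disjoint $r$-subsets have the same colour.

\begin{proof}
Let $k\ge4$ and $M=2k^2+1$. List the $k$-subsets of $\{1,\dots,k^2\}$ as $A_1,\dots,A_L$. Put $k$ facilities at the origin of the line. For each $t=1,\dots,L$, put $kM^{2t}$ clients of \emph{type} $t$ at the point $M^{-t}$. Let $\Top_\ell(z)$ be the sum of the $\ell$ largest absolute values of the entries of $z$, and define
\[\|z\|=\max_{I}\sum_{t\in I}M^{-t}\Top_{M^{2t}}(z),\]
where $I$ ranges over the index sets for which the sets $A_t$, $t\in I$, are pairwise disjoint. This is a monotone symmetric norm.

For $a\in\{1,\dots,k^2\}$, consider the set of all clients whose type $t$ satisfies $a\in A_t$, and let $z$ be its vector of distances. The clients of types smaller than $t$ have total distance at most $kM^t/(M-1)$. Hence
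\[M^{-t}\Top_{M^{2t}}(z)\le\frac{k}{M-1}+\begin{cases}1,&a\in A_t,\\1/M,&a\notin A_t.\end{cases}\]
A disjoint family has at most $k$ members, and at most one of them contains $a$. So $\|z\|\le1+k^2/(M-1)+k/M\le2$. Give each of these $k^2$ client sets weight $1/k^2$ at each facility. Every client lies in $k$ of the sets, so the configuration LP is feasible for $T=2$.

Now take any star cover. For each $t$, some facility serves at least $M^{2t}$ clients of type $t$; colour $A_t$ with such a facility. Apply the theorem of Alon, Frankl and Lov\'asz with $r=c=k$ and $q=\lfloor k/2\rfloor$. Some facility is the colour of $q$ pairwise disjoint sets, and each of them contributes at least $1$ to its load. So the gap is $\Omega(k)$.

Finally, $L\le(ek)^k$ and $\log n=O(L\log k)$. Thus $\log\log n=O(k\log k)$, which gives the stated bound.
\end{proof}

\end{document}
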